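\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\mathsf T}
\newcommand{\ind}{\mathbf 1}

\title[Large deviations of unbalanced Rademacher matrices]{Large deviations of the empirical spectral measure of unbalanced Rademacher matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be an $n\times N$ matrix of independent random signs. Assuming only that $N/n\to\infty$, we prove a full large deviation principle with speed $n^2$ for the empirical spectral measure of $(YY^\T-N\,\Id)/\sqrt{nN}$. The rate function is that of the Gaussian orthogonal ensemble, restricted to centered measures. The result extends to entries with $\EE e^{c|\xi|^\alpha}<\infty$ in the optimal range $N\gg n^{4/\alpha-1}$, and the rate function depends on their law only through the fourth moment. We also obtain large deviation principles at larger scales, up to the macroscopic one, where universality breaks down. For square symmetric sign matrices the large deviation principle remains open, but we determine exactly which measures can be reached at speed $n^2$.
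\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Setup and main results}
For a real symmetric matrix $M$, let $\mu_M$ be the uniform probability measure on its eigenvalues, counted with multiplicity. Let $m_k(\mu)$ be the $k$th moment of $\mu$. Let $G$ be an $n\times n$ GOE matrix, with off-diagonal variance $1/n$ and diagonal variance $2/n$. Ben Arous and Guionnet \cite{BAG} proved that $\mu_G$ satisfies a large deviation principle (LDP) with speed $n^2$ and good rate function
\begin{equation}\label{I}
I(\mu)=\frac14m_2(\mu)-\frac12\iint\log|x-y|\,d\mu(x)\,d\mu(y)-\frac38,
\end{equation}
where $I(\mu)=+\infty$ if $m_2(\mu)=\infty$. Their proof rests on the joint density of the eigenvalues. For a dense matrix of independent signs there is no such formula, and the existence of an LDP is a well-known open question.

Augeri \cite{Au} obtained an LDP after diluting the matrix, so that each entry carries a vanishing amount of entropy. The speed is then smaller than $n^2$, and the rate function is of a different nature. We go in the opposite direction. The matrix stays dense but becomes rectangular, with an aspect ratio that may diverge arbitrarily slowly. We show that this suffices to recover \eqref{I}.

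\begin{Def}
Let $\xi$ be a centered real random variable with variance $1$, and put $\kappa=\Var(\xi^2)$. Let $Y$ be an $n\times N$ matrix of independent copies of $\xi$, where $N=N(n)$. Set
\[
S=\frac1NYY^\T,\qquad X=\sqrt{N/n}\,(S-\Id).
\]
For $\alpha\in(0,2]$, we say that $\xi$ satisfies $(T_\alpha)$ if $\EE e^{c|\xi|^\alpha}<\infty$ for some $c>0$.
\end{Def}

Bounded and sub-Gaussian variables satisfy $(T_2)$. Rademacher variables have $\kappa=0$ and Gaussian ones have $\kappa=2$. When $N\gg n$, the measure $\mu_X$ converges to the semicircle law \cite{BY}.

For $0\le\kappa\le2$, define
\begin{equation}\label{Ik}
I_\kappa(\mu)=I(\mu)+\Big(\frac1{2\kappa}-\frac14\Big)m_1(\mu)^2 .
\end{equation}
Throughout, $0/0=0$ and $x/0=+\infty$ for $x>0$. Thus $I_0$ equals $I$ on centered measures and is infinite elsewhere.

For $\kappa>2$ we use the following theorem of Guionnet and Zeitouni \cite{GZ}. If $D_n$ are deterministic diagonal matrices with $\sup_n\|D_n\|<\infty$ and $\mu_{D_n}\to\nu$, then $\mu_{D_n+G}$ satisfies an LDP with speed $n^2$ and a good rate function $I^\nu$ depending only on $\nu$. We let $I_\kappa$ be the lower semicontinuous envelope of
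\begin{equation}\label{Fk}
F_\kappa(\mu)=\inf\Big\{I^\nu(\mu)+\frac{m_2(\nu)}{2(\kappa-2)}:\ \nu\text{ compactly supported}\Big\}.
\end{equation}

\begin{The}\label{main}
Assume that $\xi$ satisfies $(T_\alpha)$ and that $N\gg n^{4/\alpha-1}$. Then $\mu_X$ satisfies an LDP in $\mathcal P(\RR)$, for the weak topology, with speed $n^2$ and good rate function $I_\kappa$. In particular, for Rademacher entries the LDP holds with rate function $I_0$ whenever $N/n\to\infty$.
\end{The}

Centering the entries changes $YY^\T$ by a matrix of rank at most two, so the theorem also covers dense random bipartite graphs.

\begin{Cor}\label{bip}
Fix $p\in(0,1)$ and put $s=p(1-p)$. Let $\Xi$ be an $n\times N$ matrix of independent Bernoulli$(p)$ variables, with $N\gg n$. The empirical spectral measure of $(\Xi\Xi^\T-sN\,\Id)/(s\sqrt{nN})$ satisfies an LDP with speed $n^2$ and good rate function $I_\kappa$, where $\kappa=1/s-4$.
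\end{Cor}

The range of $N$ in Theorem \ref{main} is optimal. If $N/n$ is bounded and the entries are signs, the all-ones matrix has probability $e^{-O(n^2)}$. Its spectral measure is close to a Dirac mass, where $I_0$ is infinite. For $\alpha<2$ we have the following.

\begin{Pro}\label{sharp}
Let $\alpha\in(0,2)$. Assume that $\kappa<\infty$, that $\PP(|\xi|\ge x)\ge e^{-Cx^\alpha}$ for large $x$, and that $n\le N\le Cn^{4/\alpha-1}$. Then $\mu_X$ does not satisfy the large deviation upper bound with speed $n^2$ and rate function $I_\kappa$.
\end{Pro}

We next consider deviations of $S-\Id$ larger than its typical size $\sqrt{n/N}$. Put
\[
Q_\kappa(\mu)=\frac{m_1(\mu)^2}{2\kappa}+\frac{m_2(\mu)-m_1(\mu)^2}{2\max(2,\kappa)},
\]
with $Q_\kappa(\mu)=+\infty$ if $m_2(\mu)=\infty$. Let $P$ be the law of $\xi$. For a probability measure $\nu$ on $\RR^k$, let $\Sigma_\nu$ be its covariance matrix. We define $\mathcal I_P$ as the lower semicontinuous envelope of
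\begin{equation}\label{FP}
F_P(\mu)=\inf\Big\{\frac1k\Ent(\nu\mid P^{\otimes k}):\ k\ge1,\ \mu_{\Sigma_\nu}=\mu\Big\},
\end{equation}
where $\Ent$ denotes relative entropy.

\begin{The}\label{scales}
\begin{enumerate}
\item Assume $(T_\alpha)$. Let $t=t_n$ satisfy $t\gg\sqrt{n/N}$ and $t(Nt)^{1-\alpha/2}\to0$. Then $\mu_{(S-\Id)/t}$ satisfies an LDP with speed $nNt^2$ and good rate function $Q_\kappa$.
\item Assume that $\xi$ is bounded and $N\gg n$. Then $\mu_S$ satisfies an LDP with speed $nN$ and good rate function $\mathcal I_P$. For Rademacher entries, $\mathcal I_P\le\log2$ on the probability measures on $[0,\infty)$ with mean at most $1$, and $\mathcal I_P=+\infty$ elsewhere.
\end{enumerate}
\end{The}

Our last result concerns the square symmetric model.

\begin{The}\label{square}
Let $A$ be an $n\times n$ symmetric matrix whose entries on and above the diagonal are independent uniform signs. Let $\mathcal D=\{\mu:m_2(\mu)\le1,\ m_1(\mu)=0\}$. If $\mu\in\mathcal D$, then every neighbourhood $U$ of $\mu$ satisfies
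\[
\PP(\mu_{A/\sqrt n}\in U)\ge2^{-n(n+1)/2}\qquad\text{for all large }n.
\]
If $\mu\notin\mathcal D$, then some neighbourhood of $\mu$ has probability zero for all large $n$.
\end{The}

\begin{Rem}
\begin{enumerate}
\item We do not prove an LDP for $\mu_{A/\sqrt n}$. Theorem \ref{square} shows that the rate function of any such LDP, even along a subsequence, is finite exactly on $\mathcal D$ and is at most $\frac12\log 2$ there. In particular it cannot be $I_0$.
\item All laws with $\EE\xi^4\le3$ have the same rate function on centered measures. The threshold $\kappa=2$ is explained by $Q_\kappa$. Below it, the cheapest deviations have a constant diagonal. Above it, they are carried by the diagonal.
\item For the Gaussian law, the variational problem \eqref{FP} gives $\frac12\int(x-1-\log x)\,d\mu$, which is infinite when $\mu$ has an atom at $0$. Theorem \ref{scales}(2) shows that Rademacher entries behave differently at the macroscopic scale.
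\end{enumerate}
\end{Rem}

\subsection{Related work}
For Gaussian entries the eigenvalue density is explicit. Hiai and Petz \cite{HP} proved the LDP when $N/n$ converges. Jiang and Li \cite{JL} treated unbalanced Laguerre ensembles under a growth condition on $N$; this is the closest antecedent of Theorem \ref{main}.

For other entry laws, concentration of measure gives upper bounds of order $e^{-cn^2}$ \cite{GZc}. LDPs have been obtained at smaller speeds. Bordenave and Caputo \cite{BC} treated Wigner matrices with tails heavier than Gaussian, Groux \cite{Gr} the corresponding covariance matrices, and Augeri \cite{Au} sparse matrices. The mechanism in Proposition \ref{sharp} is the one found in \cite{BC,Gr}. At speed $n^2$, Buc-d'Alch\'e and Hiesmayr \cite{BH} recently derived a formal series for the rate function of a GUE matrix perturbed by a small Wigner matrix, and conjectured the corresponding LDP. Fey, van der Hofstad and Klok \cite{FHK} studied macroscopic deviations of the extreme eigenvalues of $S$ when $n$ is small compared with $N$.

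The comparison of $X$ with a Gaussian matrix has mostly been studied in total variation. There the threshold is $N\asymp n^3$, for Gaussian entries \cite{BDER,JL} and, up to logarithms, for log-concave ones \cite{BG}. Such estimates do not apply to discrete entries, and they say nothing about events of probability $e^{-cn^2}$.

Our proof uses Lindeberg's replacement method, which Chatterjee \cite{Ch} applied to Stieltjes transforms. It also uses the decoupling proof of the Hanson--Wright inequality \cite{RV}, and the classical compensation of a martingale by its conditional log-Laplace transforms. The upper bound in Theorem \ref{scales}(2) uses Csisz\'ar's conditioning argument \cite{Cs}. Placing Hadamard matrices over a block design, as in the proof of Theorem \ref{square}, goes back to Goethals and Seidel \cite{GS}; see also \cite{FMT}.

\subsection{Outline of the proof}
The matrix $X$ is a sum of $N$ independent terms, one for each column $y$ of $Y$. We replace these terms one at a time by Gaussian matrices with the same covariance, inside the Laplace functional $\EE\exp(n^2\phi(\mu_X))$. We can afford an error $o(n^2/N)$ in the exponent at each step.

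A single column may change the exponent by an amount of order $nt$, where $t=\sqrt{n/N}$. Unless $N\gg n^3$ this is not small, so the exponential cannot be expanded. We expand the exponent instead. It equals $tq(y)+t^2b(y)$ up to $O(nt^3)$, where $q$ is a centered quadratic form with bounded matrix and $b$ is a quartic polynomial. The main estimate, Proposition \ref{tilt}, is
\[
\log\EE e^{tq+t^2b}=t^2\big(\tfrac12\Var q+\EE b\big)+o(nt^2).
\]
The right-hand side depends only on the covariance of $yy^\T$. The estimate is uniform in $q$ and $b$, so we need no information on the eigenvectors under the tilted measure.

Section \ref{s:lap} sets up the Laplace functionals and Section \ref{s:tilt} proves the main estimate. Section \ref{s:comp} carries out the replacement for bounded entries, and Section \ref{s:trunc} extends it to $(T_\alpha)$. Section \ref{s:gauss} treats the resulting Gaussian matrix, which is a GOE matrix with a modified diagonal. Section \ref{s:proofs} collects the conclusions. Section \ref{s:square} proves Theorem \ref{square} by an explicit construction.

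\subsection{Notation}
We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and nuclear norms, and $|\cdot|$ for the Euclidean norm. For $T\subset[n]=\{1,\dots,n\}$, $\Pi_T$ is the coordinate projection on $T$. Constants $C,c>0$ do not depend on $n$ and may change from line to line. We denote by $G_\kappa$ the symmetric matrix with independent centered Gaussian entries, of variance $1/n$ above the diagonal and $\kappa/n$ on it.

\section{Laplace functionals and exponential approximations}\label{s:lap}

Let $\mathcal M$ be the set of sub-probability measures on $\RR$ with the vague topology. It is compact and metrizable, and it induces the weak topology on $\mathcal P(\RR)$. Rate functions are extended by $+\infty$ to $\mathcal M\setminus\mathcal P(\RR)$. The set $\mathcal K_L=\{\mu\in\mathcal P(\RR):m_2(\mu)\le L\}$ is compact, and $m_1$ is continuous on it.

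Let $\mathcal A$ be the real algebra generated by the constants and by the real and imaginary parts of the maps $\mu\mapsto\int(x-z)^{-1}d\mu(x)$, for $\operatorname{Im}z\ge1$. By the Stone--Weierstrass theorem it is dense in $C(\mathcal M)$. For a symmetric $n\times n$ matrix $E$, put
\[
\rho(E)=\frac1n\inf\big\{\|E_1\|_1+\operatorname{rank}E_2:\ E=E_1+E_2,\ E_1,E_2\text{ symmetric}\big\}.
\]
The function $\rho$ is subadditive, and $\rho(E)\le\|E\|_2/\sqrt n$.

\begin{Lem}\label{deriv}
Let $\phi\in\mathcal A$ and $\Phi(W)=n\phi(\mu_W)$. There is a constant $K$, depending only on $\phi$, such that for all symmetric $W$ and $H$,
\begin{gather*}
|D\Phi(W)[H]|\le K\|H\|_1,\qquad |D^2\Phi(W)[H,H]|\le K\|H\|_2^2,\\
|D^3\Phi(W)[H,H,H]|\le K\|H\|\,\|H\|_2^2,\qquad|\phi(\mu_{W+H})-\phi(\mu_W)|\le K\rho(H).
\end{gather*}
\end{Lem}

\begin{proof}
Let $\mathsf R=(W-z)^{-1}$, so that $\|\mathsf R\|\le1$. The $k$th derivative of $\frac1n\Tr\mathsf R$ in the direction $H$ is $(-1)^k\frac{k!}n\Tr\big(\mathsf R(H\mathsf R)^k\big)$. For $k=1,2,3$ it is bounded by $k!/n$ times $\|H\|_1$, $\|H\|_2^2$ and $\|H\|\|H\|_2^2$ respectively. The first three bounds follow from the chain rule, since $(\|H\|_1/n)^2\le\|H\|_2^2/n$ and $\|H\|_1/n\le\|H\|$. A perturbation of rank $r$ changes $\mathsf R$ by a matrix of rank at most $r$ and norm at most $2$. Together with the first bound, this gives the last one.
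\end{proof}

Given a speed $a_n\to\infty$, a function $\phi\in\mathcal A$ and a random symmetric matrix $W$, we write
\[
\Lambda_n(W)=\frac1{a_n}\log\EE e^{a_n\phi(\mu_W)}.
\]
We call $W_n^L$ \emph{exponentially good approximations} of $W_n$ if, for every $\eta>0$,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1{a_n}\log\PP\big(\rho(W_n-W_n^L)>\eta\big)=-\infty .
\]

\begin{Lem}\label{lap}
\begin{enumerate}
\item If $W_n^L$ are exponentially good approximations of $W_n$, then $\lim_L\limsup_n|\Lambda_n(W_n)-\Lambda_n(W_n^L)|=0$.
\item Let $F:\mathcal M\to[0,\infty]$ have lower semicontinuous envelope $\bar F$. Suppose that $\Lambda_n(W_n)\to\sup(\phi-F)$ for every $\phi\in\mathcal A$. Then $\mu_{W_n}$ satisfies the LDP in $\mathcal M$ with rate function $\bar F$. If $\bar F$ is infinite outside $\mathcal P(\RR)$, the LDP holds in $\mathcal P(\RR)$ and $\bar F$ is good there.
\end{enumerate}
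\end{Lem}

\begin{proof}
By Lemma \ref{deriv},
\[
e^{a_n\Lambda_n(W_n)}\le e^{a_n(\Lambda_n(W_n^L)+K\eta)}+e^{a_n\|\phi\|_\infty}\PP\big(\rho(W_n-W_n^L)>\eta\big),
\]
and the same holds with $W_n$ and $W_n^L$ exchanged. Since $\Lambda_n\ge-\|\phi\|_\infty$, this proves (1).

In (2), the convergence extends to all $\phi\in C(\mathcal M)$ by density, and $\sup(\phi-F)=\sup(\phi-\bar F)$. Bryc's theorem \cite[Theorem 4.4.2]{DZ} gives the LDP on the compact space $\mathcal M$. Its rate function is $\mu\mapsto\sup_\phi\{\phi(\mu)-\sup(\phi-\bar F)\}$, which equals $\bar F$ by lower semicontinuity. The last claim is \cite[Lemma 4.1.5]{DZ}.
\end{proof}

We shall also use the following tail bound. Let $E$ be symmetric, with independent centered Gaussian entries of variance at most $\delta/n$. Since $\EE e^{g^2/4}=\sqrt2$ for a standard Gaussian $g$,
\begin{equation}\label{gtail}
\PP\big(\|E\|_2^2\ge xn\big)\le2^{n^2}e^{-xn^2/(8\delta)}.
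\end{equation}

\section{Quadratic forms under a small tilt}\label{s:tilt}

We start with two standard inequalities.

\begin{Lem}\label{dec}
Let $M$ be an $n\times n$ matrix.
\begin{enumerate}
\item Let $(w_i,v_i)_{i\le n}$ be independent centered random vectors in $\RR^2$, and let $v'$ be an independent copy of $v$. Then
\[
\EE\exp\Big(\sum_{i\ne j}M_{ij}w_iv_j\Big)\le\max_{T\subset[n]}\EE\exp\big(4\langle w,\Pi_TM\Pi_{T^c}v'\rangle\big).
\]
\item Let $u,v$ be independent random vectors whose Laplace transforms at any $h\in\RR^n$ are at most $e^{|h|^2/2}$. If $\|M\|\le1/2$, then $\EE e^{\langle u,Mv\rangle}\le e^{\|M\|_2^2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The sum in (1) is the average of $4\langle w,\Pi_TM\Pi_{T^c}v\rangle$ over a uniform subset $T$. Apply Jensen's inequality, and note that $\Pi_Tw$ and $\Pi_{T^c}v$ are independent. For (2), let $g$ be a standard Gaussian vector. Then
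\[
\EE e^{\langle u,Mv\rangle}\le\EE e^{|Mv|^2/2}=\EE e^{\langle g,Mv\rangle}\le\EE e^{|M^\T g|^2/2}=\det(\Id-MM^\T)^{-1/2}\le e^{\|M\|_2^2}.\qedhere
\]
\end{proof}

In this section and the next, $\xi$ is centered, bounded by $R$, and has arbitrary variance $\sigma^2$. Let $y\in\RR^n$ consist of independent copies of $\xi$. Let $\mathcal F_K$ be the class of $C^2$ functions $b$ on $[-R,R]^n$ such that
\[
|b|\le Kn,\qquad|\nabla b|\le K\sqrt n,\qquad\|\nabla^2b\|\le K.
\]

\begin{Lem}\label{conc}
For all $K,\eta>0$ there are $C,c>0$ such that $\PP(|b(y)-\EE b(y)|>\eta n)\le Ce^{-cn}$ for every $b\in\mathcal F_K$.
\end{Lem}

\begin{proof}
Talagrand's inequality \cite{Ta} states that a convex $\ell$-Lipschitz function of $y$ deviates from its mean by more than $u$ with probability at most $Ce^{-cu^2/(R\ell)^2}$. Apply it to $b(y)+K|y|^2/2$ and to $K|y|^2/2$. Both are convex and $O(\sqrt n)$-Lipschitz on the cube.
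\end{proof}

\begin{Pro}\label{tilt}
Fix $K$, and let $n\to\infty$ and $t=t_n\to0$. For a symmetric matrix $J$, put $q(y)=\langle y,Jy\rangle-\sigma^2\Tr J$. Then, uniformly over $\|J\|\le K$ and $b\in\mathcal F_K$,
\[
\log\EE e^{tq(y)+t^2b(y)}=t^2\Big(\frac12\Var q(y)+\EE b(y)\Big)+o(nt^2).
\]
\end{Pro}

\begin{proof}
\emph{Step 1: a block decomposition.} Fix an integer $k$. Constants written $C_k$ may depend on $k$, and constants written $C$ do not. For a partition $T_1,\dots,T_k$ of $[n]$, put
\[
J_0=\sum_{l'<l}\Pi_{T_l}J\Pi_{T_{l'}},\qquad J_1=\sum_l\Pi_{T_l}J\Pi_{T_l}-\operatorname{diag}J .
\]
Then $\|J_0\|\le kK$ and $\|J_1\|\le2K$. If the indices are assigned to blocks independently and uniformly, the mean of $\|J_1\|_2^2$ is at most $\|J\|_2^2/k$. We may therefore fix a partition with $\|J_1\|_2^2\le K^2n/k$.

With $u=J_0y$, we have $q=q_0+q_1$, where
\[
q_0=\sum_i\big(J_{ii}(y_i^2-\sigma^2)+2y_iu_i\big),\qquad q_1=\langle y,J_1y\rangle.
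\]
The variables $y_iy_j$ for $i<j$ and $y_i^2-\sigma^2$ are pairwise uncorrelated. Hence
\begin{equation}\label{var}
\Var q_0\le Cn,\qquad0\le\Var q-\Var q_0\le Cn/k .
\end{equation}
By Hoeffding's lemma and Lemma \ref{dec}, there is $c>0$ such that
\begin{equation}\label{q1}
\log\EE e^{sq_1}\le Cs^2n/k\qquad\text{for }|s|\le c.
\end{equation}

\emph{Step 2: the compensator of $q_0$.} Let $\psi(a,h)=\log\EE e^{a(\xi^2-\sigma^2)+h\xi}$. This function and its gradient vanish at $0$. Its derivatives of order two and three are cumulants of bounded variables, so they are bounded on $\RR^2$. Define
\[
\Psi(y)=t^{-2}\sum_i\psi(tJ_{ii},2tu_i).
\]
For $i\in T_l$, the variable $u_i$ depends only on the coordinates in $T_1\cup\dots\cup T_{l-1}$. Integrating over the blocks in reverse order gives $\EE e^{tq_0-t^2\Psi}=1$. Thus
\[
d\widetilde\PP=e^{tq_0-t^2\Psi}\,d\PP
\]
is a probability measure.

We have $|\psi|\le C(a^2+h^2)$, $|\partial_h\psi|\le C(|a|+|h|)$ and $|u|\le kKR\sqrt n$. It follows that $\Psi\in\mathcal F_{C_k}$. Since also $|q_0|\le C_kn$, the density of $\widetilde\PP$ is at most $e^{C_ktn}$.

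Each row of $J_0$ has norm at most $K$, so $\EE|u_i|^3\le C$. The summands of $q_0$ are orthogonal. Taylor's formula for $\psi$ therefore gives
\begin{equation}\label{EPsi}
\EE\Psi=\tfrac12\Var q_0+O(tn).
\end{equation}

\emph{Step 3: the estimate for $q_0$.} Put $U=\Psi+b-\EE(\Psi+b)$, so that $|U|\le C_kn$ and
\[
\log\EE e^{tq_0+t^2b}=t^2\EE(\Psi+b)+\log\widetilde\EE e^{t^2U}.
\]
Fix $\eta>0$ and let $\pi=\widetilde\PP(|U|>\eta n)$. By Lemma \ref{conc}, the bound on the density and $t\to0$, we have $\pi\le e^{-c'n}$ for large $n$, where $c'=c'(k,\eta)>0$. Jensen's inequality gives
\[
\log\widetilde\EE e^{t^2U}\ge-(\eta+C_k\pi)nt^2.
\]
In the other direction,
\[
\widetilde\EE e^{t^2U}\le e^{\eta nt^2}\big(1+\pi(e^{C_knt^2}-1)\big)\le\exp\big(\eta nt^2+C_knt^2\,\pi e^{C_knt^2}\big),
\]
and $\pi e^{C_knt^2}\to0$. As $\eta$ is arbitrary, $\log\widetilde\EE e^{t^2U}=o(nt^2)$.

Write $Z=tq_0+t^2b$. We apply the above to $(rJ,rb)$, with the same partition, and use \eqref{EPsi}. For every fixed $r>0$ this yields
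\begin{equation}\label{rZ}
\log\EE e^{rZ}=t^2\Big(\frac{r^2}2\Var q_0+r\EE b\Big)+o(nt^2).
\end{equation}

\emph{Step 4: restoring $q_1$.} Let $p=1+k^{-1/2}$, with conjugate exponent $p'=1+k^{1/2}$. By H\"older's inequality,
\[
p\log\EE e^{Z/p}-\frac p{p'}\log\EE e^{-p'tq_1/p}\ \le\ \log\EE e^{Z+tq_1}\ \le\ \frac1p\log\EE e^{pZ}+\frac1{p'}\log\EE e^{p'tq_1}.
\]
By \eqref{var}, \eqref{q1} and \eqref{rZ}, both outer expressions are within $(Ck^{-1/2}+o(1))nt^2$ of $t^2(\frac12\Var q+\EE b)$. Letting $n\to\infty$ and then $k\to\infty$ completes the proof.
\end{proof}

\section{Comparison with a Gaussian matrix}\label{s:comp}

In this section and the next, $t=t_n\ge\sqrt{n/N}$ tends to $0$, and
\[
\varepsilon=\frac{\sqrt{n/N}}{t}\le1,\qquad a_n=nNt^2=\frac{n^2}{\varepsilon^2}.
\]

\begin{Pro}\label{swap}
Let $\xi$ be centered and bounded, with variance $\sigma^2$. Let $G'$ be symmetric with independent centered Gaussian entries, of variance $\sigma^4/n$ above the diagonal and $\Var(\xi^2)/n$ on it. Then for every $\phi\in\mathcal A$,
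\[
\Lambda_n\Big(\frac{YY^\T-N\sigma^2\Id}{Nt}\Big)-\Lambda_n(\varepsilon G')\longrightarrow0.
\]
\end{Pro}

\begin{proof}
Let $\Gamma=yy^\T-\sigma^2\Id$ and $\Gamma'=\sqrt n\,G'$. These centered matrices have the same covariance. The two matrices in the statement have the laws of $(Nt)^{-1}$ times a sum of $N$ independent copies of $\Gamma$ and of $\Gamma'$ respectively. We exchange the summands one at a time and condition on the others. Since $a_n\phi=Nt^2\Phi$, it suffices to prove that, uniformly over deterministic $W$,
\begin{equation}\label{onestep}
\log\EE e^{Nt^2\Phi(W+\Gamma/(Nt))}=\log\EE e^{Nt^2\Phi(W+\Gamma'/(Nt))}+o(nt^2).
\end{equation}

Let $J$ be the gradient of $\Phi$ at $W$, and let $B(H)=D^2\Phi(W)[H,H]$. Define $V$ by
\[
Nt^2\Big(\Phi\big(W+\tfrac H{Nt}\big)-\Phi(W)\Big)=t\Tr(JH)+V(H).
\]
By Lemma \ref{deriv}, $\|J\|\le K$ and $|B(H)|\le K\|H\|_2^2$. The same lemma gives
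\begin{equation}\label{V}
\Big|V(H)-\frac{B(H)}{2N}\Big|\le\frac{K\|H\|\,\|H\|_2^2}{N^2t},\qquad\|\nabla V(H)\|_2\le\frac KN\|H\|_2 .
\end{equation}
We show that, for $H=\Gamma$ and for $H=\Gamma'$,
\begin{equation}\label{ham}
\log\EE e^{t\Tr(JH)+V(H)}=\frac{t^2}2\Var\Tr(JH)+\frac1{2N}\EE B(H)+o(nt^2).
\end{equation}
The two main terms depend only on the covariance of $H$, so \eqref{ham} implies \eqref{onestep}.

\emph{The case $H=\Gamma$.} We have $\|\Gamma\|\le\|\Gamma\|_2\le Cn$. The first error in \eqref{V} is thus at most $Cn^3/(N^2t)\le Cnt^3$. Put
\[
b(y)=\frac{B(yy^\T-\sigma^2\Id)}{2Nt^2}.
\]
The first two derivatives of $\Gamma$ in a direction $v$ are $yv^\T+vy^\T$ and $2vv^\T$. On the cube, the numerator of $b$ is therefore $O(n^2)$, its gradient is $O(n^{3/2})$, and its Hessian has norm $O(n)$. Since $Nt^2\ge n$, we get $b\in\mathcal F_C$. Proposition \ref{tilt} now gives \eqref{ham}.

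\emph{The case $H=\Gamma'$.} Let $J'=\EE[\Gamma'\Tr(J\Gamma')]$. This matrix is a linear combination of $J$ and $\operatorname{diag}J$ with bounded coefficients, so $\|J'\|\le C$. Shifting the Gaussian measure gives
\[
\log\EE e^{t\Tr(J\Gamma')+V(\Gamma')}=\frac{t^2}2\Var\Tr(J\Gamma')+\log\EE e^{V(\Gamma'+tJ')}.
\]
We have $\EE\|\Gamma'+tJ'\|_2^3\le Cn^3$, so \eqref{V} yields
\[
\EE V(\Gamma'+tJ')=\frac{\EE B(\Gamma')+t^2B(J')}{2N}+O(nt^3)=\frac{\EE B(\Gamma')}{2N}+o(nt^2).
\]
The Maurey--Pisier inequality \cite{Pi} states that $\EE e^{f-\EE f}\le\EE e^{\pi^2|\nabla f|^2/8}$ for a smooth function $f$ of a standard Gaussian vector. Together with Jensen's inequality and the second bound in \eqref{V}, it gives
\[
0\le\log\EE e^{V(\Gamma'+tJ')}-\EE V(\Gamma'+tJ')\le\log\EE e^{C\|\Gamma'+tJ'\|_2^2/N^2}\le\frac{Cn^2}{N^2}.
\]
The last quantity is at most $Cnt^2/N=o(nt^2)$. This proves \eqref{ham}.
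\end{proof}

\section{Unbounded entries}\label{s:trunc}

We return to a variable $\xi$ of variance $1$.

\begin{Pro}\label{univ}
Assume $(T_\alpha)$, $t\ge\sqrt{n/N}$ and $\delta_n:=t(Nt)^{1-\alpha/2}\to0$. Then for every $\phi\in\mathcal A$,
\[
\Lambda_n\big((S-\Id)/t\big)-\Lambda_n(\varepsilon G_\kappa)\longrightarrow0.
\]
\end{Pro}

Note that $Nt\ge\sqrt{nN}\to\infty$, so the hypothesis implies $t\to0$. The proof uses a bound on bilinear forms which does not require sub-Gaussian coordinates.

\begin{Lem}\label{bil}
Let $a,b\in\RR^n$ be independent vectors, each with i.i.d.\ symmetric coordinates. Let $\|M\|\le1$, and let $r>0$ satisfy $r\EE a_1^2\le1$. Put $\omega(x)=\EE[x^4e^{rx^2}\ind_{rx^2>1/2}]$. Then
\[
\log\EE e^{r\langle a,Mb\rangle/4}\le2nr^2\big(\EE a_1^2\,\EE b_1^2+\omega(a_1)+\omega(b_1)\big).
\]
\end{Lem}

\begin{proof}
Write $a=a^-+a^+$, where $a^-_i=a_i\ind_{ra_i^2\le1/2}$, and split $b$ in the same way. By H\"older's inequality, the left-hand side is at most the average of the four numbers $\log\EE e^{r\langle a^\pm,Mb^\pm\rangle}$.

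First observe that
\[
\log\EE e^{r|a^+|^2}\le n\EE[e^{ra_1^2}\ind_{ra_1^2>1/2}]\le4nr^2\omega(a_1),
\]
and likewise for $b$. We have $\langle a^+,Mb^+\rangle\le(|a^+|^2+|b^+|^2)/2$. Hoeffding's lemma gives $\EE e^{r\langle a^+,Mb^-\rangle}\le\EE e^{r|a^+|^2/4}$, and the symmetric bound holds for $\langle a^-,Mb^+\rangle$. These three terms sum to at most $8nr^2(\omega(a_1)+\omega(b_1))$.

For the last term, condition on the absolute values of the coordinates and apply Lemma \ref{dec}(2) to their signs. The relevant matrix has norm at most $1/2$, so
\[
\EE e^{r\langle a^-,Mb^-\rangle}\le\EE\exp\Big(\sum_i\beta_i(a_i^-)^2\Big),\qquad\beta_i=r^2\sum_jM_{ij}^2(b_j^-)^2\le r/2 .
\]
Use $e^x\le1+2x$ on $[0,1]$, first to integrate over $a$ and then over $b$. Since $\sum_i\beta_i\le r^2|b^-|^2$, we obtain the bounds $\EE\exp(2r^2\EE a_1^2\,|b^-|^2)$ and then $\exp(4nr^2\EE a_1^2\,\EE b_1^2)$.
\end{proof}

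\begin{proof}[Proof of Proposition \ref{univ}]
Put
\[
\hat\xi=\xi\ind_{\xi^2\le Nt},\qquad\zeta=\hat\xi-\EE\hat\xi,\qquad\xi^L=\xi\ind_{|\xi|\le L}-\EE[\xi\ind_{|\xi|\le L}].
\]
Let $Z$ and $Y^L$ be obtained from $Y$ by applying the last two transformations entrywise. Set
\[
\hat X=\frac{ZZ^\T-\EE ZZ^\T}{Nt},\qquad X^L=\frac{Y^L(Y^L)^\T-\EE Y^L(Y^L)^\T}{Nt}.
\]

\emph{Step 1: very large entries.} Let $\ell$ be the number of entries of $Y$ with $Y_{ij}^2>Nt$. Then $YY^\T-ZZ^\T$ has rank at most $2(\ell+1)$. Moreover $|\EE\zeta^2-1|\le C(Nt)^{-2}=o(t)$, because $Nt^2\ge1$. Hence
\[
\rho\big((S-\Id)/t-\hat X\big)\le2\ell/n+o(1).
\]
By $(T_\alpha)$ and $nN\le(Nt)^2$, for large $n$,
\[
\PP(\ell\ge\eta n)\le\big(nN\,\PP(\xi^2>Nt)\big)^{\eta n}\le e^{-c\eta n(Nt)^{\alpha/2}}=e^{-c\eta a_n/\delta_n}.
\]
So $\hat X$ is an exponentially good approximation of $(S-\Id)/t$.

\emph{Step 2: moderately large entries.} Let $z$ and $y$ be the first columns of $Z$ and $Y^L$. For a symmetric $J$ with $\|J\|\le1$, let $\Delta$ be the variable $\langle z,Jz\rangle-\langle y,Jy\rangle$ minus its mean. We claim that for every $K$,
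\begin{equation}\label{claim}
\limsup_{L\to\infty}\limsup_{n\to\infty}\ \sup_{J}\ \frac1{nt^2}\log\EE e^{Kt\Delta}=0.
\end{equation}

For $Nt\ge L^2$, both $|\zeta|$ and $|\xi^L|$ are at most $1+|\hat\xi|$, and $t\hat\xi^2\le\delta_n|\xi|^\alpha$. For each fixed $K'$ and large $n$, the variables $(1+|\hat\xi|)^4e^{K't(1+|\hat\xi|)^2}$ are thus bounded by a single integrable variable. This justifies the uses of dominated convergence below.

Write
\[
\Delta=\sum_iJ_{ii}d_i+\sum_{i\ne j}J_{ij}w_iv_j,\qquad w=z-y,\quad v=z+y,
\]
where $d_i$ is $z_i^2-y_i^2$ minus its mean. By the Cauchy--Schwarz inequality we may treat the two sums separately, with $2K$ in place of $K$.

For $|s|\le2Kt$ we have $\log\EE e^{sd_1}\le4K^2t^2\,\EE[d_1^2e^{2Kt|d_1|}]$. As $n\to\infty$ the last expectation tends to $\Var(\xi^2-(\xi^L)^2)$, which tends to $0$ as $L\to\infty$. This handles the first sum.

For the second sum, apply Lemma \ref{dec}(1). By Jensen's inequality, we may then replace the two independent centered vectors by their symmetrizations $a$ and $b$, obtained by subtracting independent copies. Apply Lemma \ref{bil} with $r=32Kt$. As $n\to\infty$, the terms $\omega(a_1)$ and $\omega(b_1)$ tend to $0$, the variance $\EE b_1^2$ is at most $8$, and $\EE a_1^2$ is at most $2\EE[\xi^2\ind_{|\xi|>L}]$. This proves \eqref{claim}.

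The unit ball of the operator norm on symmetric matrices has a $1/2$-net $\mathcal N$ with at most $5^{n^2}$ points, and $\|E\|_1\le2\max_{J\in\mathcal N}\Tr(JE)$ for symmetric $E$. The variable $Nt\Tr(J(\hat X-X^L))$ is a sum of $N$ independent copies of $\Delta$. By \eqref{claim} and Chernoff's inequality, for $L\ge L_0(K)$ and large $n$,
\[
\PP\big(\|\hat X-X^L\|_1>\eta n\big)\le5^{n^2}e^{a_n}e^{-K\eta a_n/2}.
\]
Since $n^2\le a_n$ and $K$ is arbitrary, the matrices $X^L$ are exponentially good approximations of $\hat X$, hence of $(S-\Id)/t$.

\emph{Step 3: conclusion.} Let $G^L$ be the Gaussian matrix associated with $\xi^L$ in Proposition \ref{swap}. Build $G^L$ and $G_\kappa$ by rescaling the same standard Gaussian variables. We have $\Var\xi^L\to1$ and $\Var((\xi^L)^2)\to\kappa$. By \eqref{gtail}, the matrices $\varepsilon G^L$ are therefore exponentially good approximations of $\varepsilon G_\kappa$. Proposition \ref{swap} gives $\Lambda_n(X^L)-\Lambda_n(\varepsilon G^L)\to0$ for each $L$. We conclude by Lemma \ref{lap}(1).
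\end{proof}

\section{Large deviations of the Gaussian model}\label{s:gauss}

We shall use that if $g$ is a centered Gaussian vector with density proportional to $e^{-\mathcal E}$ and $\mathcal B$ is a symmetric set, then
\begin{equation}\label{shift}
\PP(g\in x+\mathcal B)\ge e^{-\mathcal E(x)}\,\PP(g\in\mathcal B).
\end{equation}
This follows by averaging the density at $x+h$ and at $x-h$.

\begin{Pro}\label{gauss}
Let $\phi\in\mathcal A$ and $\kappa\ge0$.
\begin{enumerate}
\item For $a_n=n^2$, we have $\Lambda_n(G_\kappa)\to\sup(\phi-I_\kappa)$. The function $I_\kappa$ is lower semicontinuous on $\mathcal M$, and
\begin{equation}\label{coer}
I_\kappa(\mu)\ge\frac{m_2(\mu)}{8\max(1,\kappa)}-\log2 .
\end{equation}
\item If $\varepsilon\to0$ and $a_n=n^2/\varepsilon^2$, then $\Lambda_n(\varepsilon G_\kappa)\to\sup(\phi-Q_\kappa)$. The function $Q_\kappa$ is lower semicontinuous on $\mathcal M$.
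\end{enumerate}
\end{Pro}

\begin{proof}
\emph{(1), for $0<\kappa\le2$.} The level sets of $I$ are compact, and each lies in some $\mathcal K_L$. Hence $I_\kappa$ is lower semicontinuous, including for $\kappa=0$.

Put $\theta=\frac1{2\kappa}-\frac14\ge0$. The law of $G_\kappa$ has density $(2/\kappa)^{n/2}\exp(-\theta n\sum_iG_{ii}^2)$ with respect to that of the GOE matrix $G$. We always have $\sum_iG_{ii}^2\ge nm_1(\mu_G)^2$. By orthogonal invariance,
\[
\EE\Big[\sum_iG_{ii}^2\,\Big|\,\mu_G\Big]=nm_1(\mu_G)^2+\frac{2n}{n+2}\big(m_2(\mu_G)-m_1(\mu_G)^2\big).
\]
By Jensen's inequality, the conditional expectation of the density given $\mu_G$ is thus $\exp(-\theta n^2m_1(\mu_G)^2+O(n))$, uniformly on $\{\mu_G\in\mathcal K_L\}$. By \eqref{gtail}, the complement of this event has probability at most $e^{-L'n^2}$, with $L'\to\infty$ as $L\to\infty$. Since $m_1$ is continuous on $\mathcal K_L$, the LDP of \cite{BAG} and Varadhan's lemma give the limit $\sup(\phi-\theta m_1^2-I)$.

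\emph{(1), for $\kappa=0$.} By \eqref{gtail}, the matrices $G_{1/L}$ are exponentially good approximations of $G_0$. The functions $\phi-I_{1/L}$ are upper semicontinuous and decrease to $\phi-I_0$ on the compact space $\mathcal M$. Their suprema therefore converge, and Lemma \ref{lap}(1) applies.

\emph{(1), for $\kappa>2$.} Write $G_\kappa=G+D$, where $D$ is an independent diagonal matrix with Gaussian entries of variance $(\kappa-2)/n$. Put
\[
\lambda(\nu)=\sup(\phi-I^\nu)-\frac{m_2(\nu)}{2(\kappa-2)},
\]
so that $\sup_\nu\lambda(\nu)=\sup(\phi-F_\kappa)$.

Given a compactly supported $\nu$, choose uniformly bounded diagonal matrices $D_n$ with $\mu_{D_n}\to\nu$. By \eqref{shift}, for each $\eta>0$,
\[
\PP(\|D-D_n\|\le\eta)\ge\exp\Big(-n^2\,\frac{m_2(\nu)+o(1)}{2(\kappa-2)}\Big).
\]
Restricting to this event and using \cite{GZ} and Lemma \ref{deriv}, we get $\liminf\Lambda_n(G_\kappa)\ge\lambda(\nu)$.

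For the upper bound, obtain $D^L$ by clipping the entries of $D$ to $[-L,L]$ and rounding them towards zero to multiples of $1/L$, where $L$ is an integer. Then $\rho(D-D^L)\le1/L+\|D\|_2^2/(nL^2)$. So $G+D^L$ are exponentially good approximations of $G_\kappa$. The matrix $D^L$ takes at most $(2L^2+1)^n$ values. Each value $D_n$ has probability at most $\exp(-n\Tr D_n^2/(2(\kappa-2)))$. Choose the value $D_n$ contributing most to the Laplace functional. Along any subsequence on which $\mu_{D_n}$ converges to some $\nu$, the theorem of \cite{GZ} gives $\limsup\Lambda_n(G+D^L)\le\lambda(\nu)$. By compactness and Lemma \ref{lap}(1), we conclude that $\Lambda_n(G_\kappa)\to\sup(\phi-F_\kappa)$.

In all three cases, Lemma \ref{lap}(2) now gives an LDP in $\mathcal M$. Apply its lower bound to the open set $\mathcal M\setminus\mathcal K_L$ and compare with \eqref{gtail}. This shows that the rate function is infinite outside $\mathcal P(\RR)$ and satisfies \eqref{coer}. For $\kappa>2$, the envelope of $F_\kappa$ in $\mathcal M$ is therefore $I_\kappa$.

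\emph{(2).} Lower semicontinuity follows from that of $m_2$ and the continuity of $m_1$ on each $\mathcal K_L$. The density of $G_\kappa$ is proportional to $e^{-\mathcal E}$, where
\[
\mathcal E(M)=\frac n2\sum_{i<j}M_{ij}^2+\frac n{2\kappa}\sum_iM_{ii}^2 .
\]
For $\kappa=0$ this is understood on matrices with zero diagonal. Since $nm_1(\mu_M)^2\le\sum_iM_{ii}^2\le\Tr M^2$, we have $\mathcal E(M)\ge n^2Q_\kappa(\mu_M)$. Equality holds if $\kappa\ge2$ and $M$ is diagonal, or if $\kappa\le2$ and $M$ has constant diagonal.

For $\eta\in(0,1)$ we have $a_nQ_\kappa(\mu_{\varepsilon G_\kappa})\le\mathcal E(G_\kappa)$ and $\EE e^{(1-\eta)\mathcal E(G_\kappa)}\le\eta^{-n^2/2}=e^{o(a_n)}$. Hence
\[
\limsup\Lambda_n(\varepsilon G_\kappa)\le\sup\big(\phi-(1-\eta)Q_\kappa\big).
\]
As $\phi$ is bounded, letting $\eta\to0$ gives the upper bound.

Conversely, suppose $Q_\kappa(\mu)<\infty$. Every symmetric matrix is orthogonally similar to one with constant diagonal. We can thus choose $M_n$ with $\mu_{M_n}\to\mu$ and $\mathcal E(M_n)/n^2\to Q_\kappa(\mu)$. By \eqref{shift},
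\[
\PP\big(\|\varepsilon G_\kappa-M_n\|_2\le\eta\sqrt n\big)\ge e^{-a_n(Q_\kappa(\mu)+o(1))}.
\]
With Lemma \ref{deriv}, this gives the lower bound.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{scales} and of Proposition \ref{sharp}}\label{s:proofs}

\subsection{Proofs of Theorem \ref{main}, Corollary \ref{bip} and Theorem \ref{scales}(1)}
Take $t=\sqrt{n/N}$. Then $\varepsilon=1$ and $\delta_n=n(nN)^{-\alpha/4}$, which tends to $0$ exactly when $N\gg n^{4/\alpha-1}$. Theorem \ref{main} follows from Propositions \ref{univ} and \ref{gauss}(1) and Lemma \ref{lap}(2). Theorem \ref{scales}(1) follows in the same way from Proposition \ref{gauss}(2).

For Corollary \ref{bip}, take $Y_{ij}=(\Xi_{ij}-p)/\sqrt s$, so that $\kappa=1/s-4$. The matrix in the corollary differs from $X$ by a matrix of rank at most two. By Lemma \ref{deriv}, its Laplace functionals have the same limits.

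\subsection{Proof of Theorem \ref{scales}(2)}
Let $|\xi|\le R$ and $a_n=nN$. The function $F_P$ is infinite outside the compact set of probability measures on $[0,\infty)$ with mean at most $R^2$. By Lemma \ref{lap}(2), it suffices to show that $\Lambda_n(S)\to\sup(\phi-F_P)$.

\emph{Upper bound.} We have $\|S\|_1\le R^2n$. The range of $S$ is therefore covered by $(1+2R^2/\eta)^{n^2}=e^{o(a_n)}$ closed balls of radius $\eta n$ for the nuclear norm. Let $\mathcal B$ be such a ball with $\PP(S\in\mathcal B)>0$, and let $\mathbb Q=\PP(\,\cdot\mid S\in\mathcal B)$. Under $\mathbb Q$ the columns have a common law $\nu$. Superadditivity of relative entropy gives
\[
-\log\PP(S\in\mathcal B)=\Ent(\mathbb Q\mid\PP)\ge N\Ent(\nu\mid P^{\otimes n})\ge a_nF_P(\mu_{\Sigma_\nu}).
\]
By convexity $\EE_{\mathbb Q}S\in\mathcal B$, and $\EE_{\mathbb Q}S-\Sigma_\nu$ has rank at most one. Thus $\rho(S-\Sigma_\nu)\le2\eta+1/n$ whenever $S\in\mathcal B$. By Lemma \ref{deriv}, the contribution of $\mathcal B$ to $\EE e^{a_n\phi(\mu_S)}$ is at most $\exp\big(a_n(\sup(\phi-F_P)+2K\eta+K/n)\big)$. Sum over the balls and let $\eta\to0$.

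\emph{Lower bound.} Let $\nu$ be a probability measure on $\RR^k$ with $\Ent(\nu\mid P^{\otimes k})<\infty$. Let $\nu_n$ be the product of $\lfloor n/k\rfloor$ copies of $\nu$, completed by copies of $P$, and let $\mathbb Q=\nu_n^{\otimes N}$. Then
\[
\EE_{\mathbb Q}\|S-\EE_{\mathbb Q}S\|_2^2\le R^4n^2/N=o(n).
\]
Moreover $\EE_{\mathbb Q}S-\Sigma_{\nu_n}$ has rank at most one, and $\mu_{\Sigma_{\nu_n}}\to\mu_{\Sigma_\nu}$. The Gibbs variational inequality gives
\[
\Lambda_n(S)\ge\EE_{\mathbb Q}\phi(\mu_S)-\frac{\Ent(\mathbb Q\mid\PP)}{nN}\longrightarrow\phi(\mu_{\Sigma_\nu})-\frac1k\Ent(\nu\mid P^{\otimes k}).
\]

\emph{Rademacher entries.} Here $R=1$, which gives the claim on the infinite values. Let $h_1,\dots,h_k$ be the columns of a Hadamard matrix, and let $\lambda_1,\dots,\lambda_k\ge0$ have sum $k$. Let $\nu$ give mass $\lambda_i/(2k)$ to each of $\pm h_i$. Then $\Sigma_\nu$ has eigenvalues $\lambda_1,\dots,\lambda_k$, and $\Ent(\nu\mid P^{\otimes k})\le k\log2$. As $k$ ranges over the powers of $2$, these spectra are dense among the measures on $[0,\infty)$ with mean at most $1$, since any missing mean can be placed on a single eigenvalue. \qed

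\subsection{Proof of Proposition \ref{sharp}}
Write $Y=(D+E,\,Y')$, where $D$ and $E$ are the diagonal and off-diagonal parts of the first $n$ columns. Fix a large $K$. The event $\{D^2\succeq K\sqrt{nN}\,\Id\}$ has probability at least
\[
\exp\big(-CK^{\alpha/2}n(nN)^{\alpha/4}\big)\ge\exp(-C'K^{\alpha/2}n^2).
\]
We have $(D+E)(D+E)^\T\succeq\frac12D^2-EE^\T$. On this event, therefore,
\[
X\succeq\frac K2\Id+X',\qquad X'=\frac{Y'Y'^\T-EE^\T-N\,\Id}{\sqrt{nN}}.
\]
The matrix $X'$ is independent of $D$, and $\EE\|X'\|_2^2\le Cn$ because $N\ge n$ and $\kappa<\infty$. For large $K$, with probability at least $1/2$, at most $n/2$ eigenvalues of $X'$ are below $-K/4$. In that case $\mu_X$ belongs to the closed set $\{\mu:\mu([K/4,\infty))\ge1/2\}$. By \eqref{coer}, $I_\kappa\ge cK^2-\log2$ on this set. For large $K$ this exceeds $C'K^{\alpha/2}$, so the upper bound fails. \qed

\section{Sign matrices with a prescribed spectral measure}\label{s:square}

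We prove Theorem \ref{square}. Every realization of $A$ satisfies $m_2(\mu_{A/\sqrt n})=1$ and $|m_1(\mu_{A/\sqrt n})|\le n^{-1/2}$. As $\mathcal K_1$ is compact and $m_1$ is continuous on it, every limit point lies in $\mathcal D$. This is the second assertion.

Call $\mu$ \emph{attainable} if there are symmetric sign matrices $A_n$, one for each $n$, with $\mu_{A_n/\sqrt n}\to\mu$. The attainable measures form a closed set, and we must show that it contains $\mathcal D$.

A \emph{signed graph} is a nonzero symmetric matrix $T$ with entries in $\{-1,0,1\}$ and zero diagonal. We write $d(T)$ for its average degree. Hadamard matrices exist in all orders $2^a12^b$, and the ratio of consecutive such orders tends to $1$.

\begin{Lem}\label{flat}
Every $\mu\in\mathcal D$ is a limit of measures $\mu_{T/\sqrt{d(T)}}$, where $T$ is a signed graph.
\end{Lem}

\begin{proof}
Empirical measures with mean $0$ and variance $1$ are dense in $\mathcal D$, since missing variance can be placed on two opposite points. A traceless symmetric matrix is orthogonally similar to one with zero diagonal. After a small perturbation we may thus assume that $\mu=\mu_M$, where $M$ is $k\times k$, has zero diagonal and no other zero entry, and satisfies $\|M\|_2^2=k$.

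For $\tau\subset[k]$, let $\chi_\tau$ be the function on pairs $\{u,v\}\subset[k]$ which equals $1$ if $\tau$ contains exactly one of $u,v$, and $0$ otherwise. The indicator of the pair $\{u,v\}$ is $\frac12(\chi_{\{u\}}+\chi_{\{v\}}-\chi_{\{u,v\}})$. Hence there are real numbers $x_\tau$ with
\[
\sum_\tau x_\tau\chi_\tau(u,v)=2\log|M_{uv}|\qquad\text{for all }u\ne v.
\]
Since $\sum_\tau\chi_\tau$ is constant, adding the same large number to every $x_\tau$ only shifts these sums by a constant. Given $\eta>0$, we can therefore choose Hadamard orders $h_\tau$ and a number $c>0$ such that
\[
c\le|M_{uv}|\prod_\tau h_\tau^{-\chi_\tau(u,v)/2}\le(1+\eta)c\qquad\text{for all }u\ne v.
\]

Let $O_\tau$ be a Hadamard matrix of order $h_\tau$ divided by $\sqrt{h_\tau}$. Let $U_u$ be the tensor product over $\tau$ of $O_\tau$ if $u\in\tau$, and of the identity of order $h_\tau$ otherwise. The block matrix $M'=(M_{uv}U_uU_v^\T)_{u,v}$ is orthogonally similar to $M\otimes\Id$, so $\mu_{M'}=\mu$. The nonzero entries of $U_uU_v^\T$ have modulus $\prod_\tau h_\tau^{-\chi_\tau(u,v)/2}$. All nonzero entries of $M'$ thus have modulus in $[c,(1+\eta)c]$.

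Let $T$ be the matrix of signs of $M'$, and let $k'$ be its order. Then $\|M'-cT\|_2\le\eta\|M'\|_2$. Both $M'$ and $T/\sqrt{d(T)}$ have Hilbert--Schmidt norm $\sqrt{k'}$, so they are at distance at most $2\eta\sqrt{k'}$. As $\eta$ is arbitrary, the Hoffman--Wielandt inequality completes the proof.
\end{proof}

\begin{Lem}\label{dense}
For every signed graph $T$, the measure $\mu_{T/\sqrt{d(T)}}$ is attainable.
\end{Lem}

\begin{proof}
Let $T$ have $k$ vertices and $e$ edges, so that $d=d(T)=2e/k$. Place its vertices at $2,4,\dots,2^k$ in $\mathbb Z/q\mathbb Z$, where $q=2^{k+2}$. The differences between distinct vertices are all distinct, so the $q$ translates of $T$ are edge-disjoint. Their union $T^*$ is $2e$-regular, and each vertex lies in $k$ translates.

Wilson's theorem \cite{Wi} states the following. For a fixed graph with $f$ edges and greatest common divisor of degrees $g$, the complete graph $K_v$ decomposes into copies of that graph for all large $v$ such that $f\mid\binom v2$ and $g\mid v-1$. Apply it to $T^*$. For all large $v\equiv1\pmod{2eq}$, we obtain a decomposition of $K_v$ into copies of $T$ in which each vertex lies in exactly $r=(v-1)/d$ copies.

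Let $h$ be the least number of the form $2^a12^b$ with $h\ge r$, so that $h/r\to1$. Let $\mathsf H$ be a Hadamard matrix of order $h$. At each vertex $i$ of $K_v$, give distinct labels in $[h]$ to the copies containing $i$. This embeds the direct sum of all the signed copies of $T$, padded with zeros, as a matrix $\hat T$ indexed by $[v]\times[h]$. We have $\mu_{\hat T}\to\mu_T$ as $v\to\infty$.

The diagonal $h\times h$ blocks of $\hat T$ vanish. Every other block has exactly one nonzero entry, because each edge of $K_v$ lies in exactly one copy. Hence all the off-diagonal blocks of
\[
A'=(\Id\otimes\mathsf H)\,\hat T\,(\Id\otimes\mathsf H)^\T
\]
are sign matrices. The eigenvalues of $A'/\sqrt{vh}$ are those of $\hat T$ multiplied by $\sqrt{h/v}$, which tends to $1/\sqrt d$.

Fill the diagonal blocks of $A'$ with ones. This changes $A'/\sqrt{vh}$ by a matrix of squared Hilbert--Schmidt norm $h=o(vh)$, so it does not affect the limiting measure. Finally, for each $n$ choose $v$ with $vh\le n$ and $vh/n\to1$. Completing the matrix with arbitrary signs is a perturbation of rank $o(n)$.
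\end{proof}

By Lemmas \ref{flat} and \ref{dense}, every $\mu\in\mathcal D$ is attainable. Each symmetric sign matrix has probability $2^{-n(n+1)/2}$, which proves Theorem \ref{square}. \qed

\end{document}
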